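\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\Pc}{\mathcal P}
\newcommand{\En}{\mathbf E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\psup}{\operatorname{sup}^+}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[]{On the ergodic averages of complete contractions on noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

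\begin{abstract}
We prove that every complete contraction on a noncommutative Haagerup $L^p$-space, $1<p\neq2<\infty$, satisfies the maximal ergodic inequality, with a constant depending only on $p$. The operator is not assumed to be positive or decomposable, nor to act on any other $L^q$-space. In the semifinite case, its ergodic averages converge bilaterally almost uniformly. We also obtain Doob's inequality for chains of completely contractive projections. The theorem is false for $p=2$.
\end{abstract}

\maketitle
{\it Keywords: Complete contractions, contractive projections, Haagerup $L^p$-spaces, maximal inequalities, ergodic theorems.}

\section{Introduction}

If $T$ is a contraction on a reflexive Banach space, its averages
\[A_n:=\frac1n\sum_{k=0}^{n-1}T^k\]
converge strongly to a contractive projection. On $L^p$-spaces with $p\neq2$, such projections are very rigid. In the commutative case they are weighted conditional expectations \cite{Ando}. On Schatten spaces their ranges were classified by Arazy and Friedman \cite{AF}, and the completely contractive case was settled by Le Merdy, Ricard and Roydor \cite{LRR}. Over general von Neumann algebras, Arhancet and Raynaud \cite{AR} treated the 2-positive projections, and Arhancet \cite{Adec} and Boffy \cite{Bof} the contractively decomposable ones. Boffy's description rests on realizing the projection as a corner of a completely positive contractive projection. Arhancet \cite{Amod} has since shown that, in some cases, decomposability follows from a matricial norm condition alone. These results suggest that for $p\neq2$ complete contractivity can replace positivity. We show that this is true of the averaging process itself.

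Akcoglu \cite{Akc} proved that the averages of a positive contraction on a classical $L^p$-space satisfy a maximal inequality and converge almost everywhere. For invertible isometries and $p\neq2$, positivity is not needed \cite{IT}. For $p=2$ it cannot be dropped \cite{Bur,AS}. In the noncommutative setting, Junge and Xu \cite{JX} proved the maximal inequality for positive maps contracting both $L^1$ and $L^\infty$. Akcoglu's dilation method is not available there \cite{JL}. Hong, Ray and Wang \cite{HRW} treated the closed convex hull of the positive Lamperti contractions, and all positive contractions are covered by the recent preprint \cite{NCA}. A completely bounded map need not be decomposable \cite{AK}, so a complete contraction need not have any positive map behind it to which these theorems could be applied.

\begin{definition}
Let $1<p<\infty$. A map $T:L^p(\M)\to L^p(\M)$ is a complete contraction if $\Id\otimes T$ is a contraction on $L^p(M_n(\M))$ for every $n$. For a family $(x_n)$ in $L^p(\M)$, the maximal norm is
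\[\|\psup_nx_n\|_p:=\inf\|a\|_{2p}\,\sup_n\|y_n\|_\infty\,\|b\|_{2p},\]
the infimum running over all factorizations $x_n=ay_nb$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $1<p\neq2<\infty$, let $\M$ be a von Neumann algebra, let $T$ be a complete contraction on $L^p(\M)$ and let $x\in L^p(\M)$.
\begin{enumerate}
\item We have $\|\psup_nA_nx\|_p\leq C_p\|x\|_p$.
\item If $p<2$ and $0<\alpha<p$, there is $y\in L^{p/\alpha}(\M)_+$ such that $|A_nx|^\alpha\leq y$ for all $n$, and $\|y\|_{p/\alpha}\leq C_{p,\alpha}\|x\|_p^\alpha$.
\end{enumerate}
The constants depend neither on $\M$ nor on $T$.
\end{theorem}

\begin{corollary}\label{individual}
In this situation, let $Px=\lim_nA_nx$. Then
\[\lim_{N\to\infty}\|\psup_{n\geq N}(A_nx-Px)\|_p=0.\]
If $\M$ is semifinite and $L^p(\M)$ is the tracial space, then $A_nx\to Px$ bilaterally almost uniformly: for every $\eps>0$ there is a projection $e\in\M$, with $1-e$ of trace at most $\eps$, such that $\|e(A_nx-Px)e\|_\infty\to0$.
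\end{corollary}

\begin{corollary}\label{doob}
Let $1<p\neq2<\infty$ and let $(P_j)_{j\geq1}$ be completely contractive projections on $L^p(\M)$ with $P_iP_j=P_{\min(i,j)}$. Then $\|\psup_jP_jx\|_p\leq C_p\|x\|_p$ for all $x$.
\end{corollary}

Every contraction on $L^2$ is completely contractive, so Theorem \ref{main} fails for $p=2$ by \cite{Bur,AS}. The theorem neither contains nor follows from \cite{NCA}, since a positive contraction need not be completely contractive. We do not treat arbitrary contractions, and we make no attempt to optimize the constants.

The proof treats the dyadic averages as an approximate martingale. An energy measures how far a vector is from being invariant, and it is preserved by the duality map. Below the exponent 2, the duality map is an integral of resolvents. Applied to block matrices, it therefore produces all noncommutative words in resolvents. This gives enough approximately adapted elements to run a stopping argument.

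Several ideas are borrowed. Words are recovered from matricial $L^p$-norms in de la Salle's work on complete isometries \cite{dlS}. Lemma \ref{kato} is a nonlinear form of Kato's theorem on fractional powers \cite{Kato}. The telescoping in Proposition \ref{calculus} follows Meyer \cite{Mey}. The stopping argument is a smooth substitute for Cuculescu's projections \cite{Cuc}, and Lemma \ref{positive}(3) comes from the interpolation method of \cite{JX}.

\medskip
\textbf{Structure of the paper}
\begin{itemize}
\item \textbf{Section 2} reduces the problem to finite traces and collects inequalities in $L^p$.
\item \textbf{Section 3} introduces the energy and the regular sequences.
\item \textbf{Section 4} shows that smooth noncommutative functions produce regular sequences.
\item \textbf{Section 5} contains the stopping argument and the proofs of the main results.
\end{itemize}

\section{Preliminaries on noncommutative $L^p$-spaces}

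\subsection{Maximal norms and reduction to finite traces}
We refer to \cite{PX} for $L^p$-spaces and to \cite{J} and \cite[Section 2]{JX} for the following facts. The maximal norm of a family is the supremum of those of its finite subfamilies. For a positive family, it is the least norm of a common majorant. It is also the supremum of $\sum\Tr(x_nc_n)$ over $c_n\geq0$ with $\|\sum c_n\|_{p'}\leq1$. Moreover,
\begin{equation}\label{block}
\begin{bmatrix}y&x_n\\x_n^*&y'\end{bmatrix}\geq0\ \text{ for all }n\quad\Longrightarrow\quad\|\psup_nx_n\|_p\leq(\|y\|_p\|y'\|_p)^{1/2}.
\end{equation}
This applies when $|x_n^*|\leq y$ and $|x_n|\leq y'$. In particular $\|\psup_nx_n\|_p^p\leq\sum\|x_n\|_p^p$.

It suffices to prove Theorem \ref{main} for finitely many averages and a finite trace. Indeed, compressing $T$ by a projection supporting the orbit of $x$, we may assume that $\M$ is $\sigma$-finite. Haagerup's reduction theorem \cite{HJX} gives an algebra $\N\supset\M$ and finite subalgebras $\N_j$, with normal state-preserving conditional expectations onto $\M$ and $\N_j$. These induce completely contractive projections $Q,Q_j$ on $L^p(\N)$, and $Q_j\to\Id$ strongly. The maps $T_j=Q_jTQ$ are complete contractions on $L^p(\N_j)$, and $T_j^kQ_jx\to T^kx$. Both inequalities pass to the limit, since $x\mapsto|x|^\alpha$ is continuous \cite{Ric}. They return to $\M$ because $Q$ contracts maximal norms \cite{HJX}.

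From now on, $\M$ has a finite faithful normal trace $\Tr$. We write $L^q$ for the finite matrices over $L^q(\M)$, completed by zeros when necessary, and $\la x,y\ra=\operatorname{Re}\Tr(y^*x)$. We fix conjugate exponents
\[1<s<2<r<\infty,\qquad p\in\{s,r\}.\]
Passing to the adjoint if $p=r$, we let $T$ act on $L^s$, and $T^*$, with averages $A_n^*$, act on $L^r$. Both act entrywise. The constants $C,c>0$, and those in $\lesssim$ and $\approx$, depend only on the fixed exponents. They never depend on the size of the matrices.

\subsection{A distance and a resolvent}
For $1<q<\infty$ and $x=u|x|$, $x'=u'|x'|$, $y$ in $L^q$, set
\begin{gather*}
Jx=u|x|^{q-1}\in L^{q'},\qquad d(x,x')=\big\|u|x|^{q/2}-u'|x'|^{q/2}\big\|_2,\\
B_x(y)=\tfrac1q\|x+y\|_q^q-\tfrac1q\|x\|_q^q-\la y,Jx\ra .
\end{gather*}
Then $JJx=x$ and $d(Jx,Jx')=d(x,x')$. The function $B_x$ is convex and nonnegative. Its Legendre transform is $B_{Jx}$, whence Young's inequality $\la y,z\ra\leq B_x(y)+B_{Jx}(z)$.

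The joint spectral measure $\varpi$ of two selfadjoint operators $a,b$ is the spectral measure, at the vector $1$, of left multiplication by $a$ and right multiplication by $b$. Thus $\Tr(f(a)g(b))=\int f\otimes g\,d\varpi$. Put $\tilde x=\left[\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right]$ and take for $\varpi$ the joint spectral measure of $\tilde x,\tilde x'$. The corresponding scalar inequalities give
\begin{equation}\label{Bd}
B_x(x'-x)\approx d(x,x')^2\approx\int(u-v)^2(|u|+|v|)^{q-2}\,d\varpi(u,v).
\end{equation}
In particular,
\begin{equation}\label{left}
\big\||x^*|^{r/2-1}y\big\|_2^2\lesssim B_x(y),\qquad x,y\in L^r.
\end{equation}
By Clarkson's inequality,
\begin{equation}\label{clarkson}
B_x(y)+B_x(-y)\leq\tHmm

\end{equation}

\end{document}
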